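\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}

\newcommand{\aA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\vV}{\mathcal{V}}
\newcommand{\zZ}{\mathcal{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bmm}{\mathbf{m}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
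\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\partial}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\rs}{\mathrm{s}}
\newcommand{\rw}{\mathrm{w}}

\begin{document}

\title{Homogenisation of the two dimensional generalised parabolic Anderson model with bounded measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the generalised parabolic Anderson model on the two dimensional torus with a coefficient field that is only bounded, measurable and uniformly elliptic. It may be non-symmetric and depend on time. We show that the Wick renormalised approximations converge globally in time, uniformly in the coefficient field, and that the solution and its flux are continuous under $H$-convergence. Thus renormalisation commutes with homogenisation whenever the linear operator homogenises, in particular for stationary ergodic coefficients. For periodic fields and random checkerboards at scale $\eps$, and Lipschitz initial data, we obtain the rate $\eps^\beta$ for every $\beta<1$. In the periodic case we show that $\beta=1$ is false.

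The proof combines a flow transformation, the solution of the adjoint linear equation, and a parabolic div-curl estimate in Besov--Morrey spaces. It uses no regularity theory beyond that of De Giorgi, Nash and Moser.
\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns the dependence on the coefficient field $a$ of the generalised parabolic Anderson model (gPAM)
\begin{equation}\label{e:formal}
 \d_t u=\lL_a u+g(u)\big(\xi-\infty_a\,g'(u)\big)\;,\qquad \lL_a=\div(a\nabla)\;,
\end{equation}
where $\xi$ is spatial white noise on $\T^2=(\R/\Z)^2$. Chen, Fehrman and Xu \cite{CFX} proved that \eqref{e:formal} homogenises when $a=A(\cdot/\eps)$ with $A$ periodic, independent of time and of class $C^3$. Their rate is $\eps^\theta$ for some unspecified $\theta>0$, and they leave the case of random coefficients open. We remove all three assumptions on the coefficients and determine the exponent.

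\begin{assumption}\label{a:main}
For a fixed $\lambda>0$, the field $a$ belongs to the set $\aA$ of measurable maps $\R\times\T^2\to\R^{2\times2}$ with $e\cdot ae\ge\lambda|e|^2$ and $|ae|\le\lambda^{-1}|e|$ for all $e\in\R^2$. The function $g$ is of class $C^3$, and $g,g',g'',g'''$ are bounded.
\end{assumption}

Write $a^*(t,x)=a^\sT(-t,x)$ and $Q_\rho(t,x)=(t-\rho^2,t]\times B(x,\rho)\subset\R\times\R^2$. By the theorem of Nash and Moser \cite{Nash,Moser}, there are $\alpha\in(0,1]$ and $C_\alpha$, depending only on $\lambda$, such that every weak solution of $\d_th=\lL_ah$ or of $\d_th=\lL_{a^*}h$ in $Q_R(z)$ satisfies
\begin{equation}\label{e:nash}
 \osc_{Q_\rho(z)}h\le C_\alpha\Big(\frac\rho R\Big)^\alpha\Big(R^{-4}\int_{Q_R(z)}h^2\Big)^{1/2}\;,\qquad 2\rho\le R\le1\;.
\end{equation}
If a subfamily of $\aA$ satisfies \eqref{e:nash} with a larger $\alpha$, then all our statements hold on that subfamily with that $\alpha$. For constant matrices one can take $\alpha=1$. For the fields $A(N^2t,Nx)$ with $A$ periodic and continuous, one can take any $\alpha<1$, uniformly in $N$ \cite{GS}.

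We give \eqref{e:formal} the same meaning as \cite{CFX}. Let $\varrho\in C_c^\infty(\R^2)$ have integral one, and for $\delta\in(0,1]$ let $\varrho_\delta=\delta^{-2}\varrho(\cdot/\delta)$ and $\xi^{(\delta)}=\varrho_\delta*\xi$. Let $\Pi_0$ denote the spatial mean and $\Pi_0^\perp=\id-\Pi_0$. Let $X_a^{(\delta)}$ be the bounded solution with zero spatial mean of $(\d_t-\lL_a)X=\Pi_0^\perp\xi^{(\delta)}$ on $\R\times\T^2$; it does not depend on time if $a$ does not. We define $u_a^{(\delta)}$ as the solution of
\begin{equation}\label{e:regularised}
 \d_tu=\lL_au+g(u)\big(\xi^{(\delta)}-C_a^{(\delta)}g'(u)\big)\;,\quad u(0)=\psi\;,\qquad C_a^{(\delta)}=\E\big(\nabla X_a^{(\delta)}\cdot a\nabla X_a^{(\delta)}\big)\;.
\end{equation}
It exists for all times by \eqref{e:C_series} and Lemma~\ref{lem:classical}. If $a$ is random, we assume that it is independent of $\xi$, and the expectation in \eqref{e:regularised} is over $\xi$ only.

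We say that $a_n$ \emph{$H$-converges} to $a$ if the following holds on every bounded time interval. For all initial data and right hand sides $f$ in $L^2$, the solutions of $(\d_t-\lL_{a_n})w_n=f$ and $(\d_t-\lL_a)w=f$ satisfy $w_n\rightharpoonup w$ and $a_n\nabla w_n\rightharpoonup a\nabla w$ weakly in $L^2$ (see \cite{ZKO}). For time independent fields, this follows from the elliptic $H$-convergence of \cite{MT} by the Laplace transform.

We say that $a$ is \emph{$\eps$-close} to a constant matrix $\bar a\in\aA$ if there are functions $\phi_1,\phi_2$ on $\R\times\T^2$ with $\nabla\phi_i\in L^2_{\rm loc}$ such that
\begin{equation}\label{e:close}
 b_i:=a(e_i+\nabla\phi_i)-\bar ae_i\;,\qquad \d_t\phi_i=\div b_i\;,\qquad \|\phi_i\|_{L^\infty}+\|b_i\|_{B^{-1}_\infty}\le\eps\;,
\end{equation}
and if the same is true for $(a^*,\bar a^\sT)$. Here $B_\infty^{-1}$ is the parabolic H\"older--Besov space defined below. Finally, for random variables $A_\iota$ and numbers $r_\iota$, we write $A_\iota=O_\P(r_\iota)$ if $\sup_\iota\P(A_\iota>Kr_\iota)\to0$ as $K\to\infty$. Our main result is the following, where norms are taken on $[0,T]\times\T^2$.

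\begin{thm}\label{thm:main}
Let $T>0$, $0<\nu<\alpha$ and $\psi\in\cC^\nu(\T^2)$.
\begin{enumerate}
\item[(i)] For every $a\in\aA$, as $\delta\to0$, $u_a^{(\delta)}$ converges in probability in $\cC_\fs^\nu$, and $a\nabla u_a^{(\delta)}$ converges in probability in $H^{-s}_{\rm loc}((0,T)\times\T^2)$ for every $s>0$. The limits, denoted by $u_a=u_a^{(0)}$ and $a\nabla u_a$, do not depend on $\varrho$. For every $\theta<1-\nu$, uniformly in $a$ and $\delta$,
\[
 \|u_a^{(\delta)}-u_a\|_{\cC_\fs^\nu}=O_\P(\delta^\theta)\;.
\]
\item[(ii)] Let $a_n\in\aA$ $H$-converge to $a\in\aA$, and let $\delta_n\in[0,1]$ tend to $0$. Suppose $\psi\in\cC^{\nu'}$ for some $\nu'>\nu$, and start $u_{a_n}^{(\delta_n)}$ from $\psi_n$, where $\psi_n\to\psi$ in $\cC^\nu$. Then $u_{a_n}^{(\delta_n)}\to u_a$ and $a_n\nabla u_{a_n}^{(\delta_n)}\to a\nabla u_a$ in probability, in the spaces of (i).
\item[(iii)] Let $\psi\in\cC^\gamma$ and $0<\beta<\gamma<1$. Uniformly in $\eps>0$, in $\delta\in[0,1]$ and in all $a$ that are $\eps$-close to $\bar a$,
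\[
 \|u_a^{(\delta)}-u_{\bar a}^{(\delta)}\|_{L^\infty}=O_\P(\eps^\beta)\;.
\]
\end{enumerate}
\end{thm}

\begin{proof}
The proof relies on Theorems~\ref{thm:det}, \ref{thm:flux} and~\ref{thm:stochastic} and Proposition~\ref{prop:fixed_delta}, which are established below.

Take $0<\kappa<\nu/4$. By Theorem~\ref{thm:stochastic}(a), the data of \eqref{e:regularised} have size $O_\P(1)$ in the sense of \eqref{e:size}. By Theorems~\ref{thm:det}(b) and~\ref{thm:stochastic}(b), the solutions built from two mollifiers at scales $\bar\delta\le\delta$ differ by $O_\P(\delta^\theta)$ in $\cC_\fs^\nu$, uniformly in $a$. Interpolating the two bounds of Theorem~\ref{thm:flux} shows that the localised fluxes are Cauchy in probability in $B_2^{-2\kappa}$, hence in $H^{-3\kappa}_{\rm loc}$, again uniformly in $a$. As $\kappa$ is arbitrarily small, (i) follows.

In (ii), the same two deterministic theorems allow us to replace $\psi_n$ by $\psi$, and we may assume $\nu'<\alpha$. By the uniformity in $a$, it suffices to prove convergence as $n\to\infty$ for fixed $\delta>0$. This is Proposition~\ref{prop:fixed_delta} with exponent $\nu'$, combined with interpolation and the compactness of $L^2\subset H^{-s}_{\rm loc}$.

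For (iii), decrease $\nu$ so that $\beta<\gamma-2\nu$. Theorem~\ref{thm:stochastic}(a) applies to $\bar a$ with $\gamma$ in place of $\nu$, because constant matrices satisfy \eqref{e:nash} with $\alpha=1$. Theorems~\ref{thm:det}(c) and~\ref{thm:stochastic}(c) then give the claim for $\delta>0$, and (i) gives it for $\delta=0$.
\end{proof}

In the following examples, $\bar A$ is the usual homogenised matrix, and $\lambda$ is taken small enough that $\bar A\in\aA$.

\begin{cor}\label{cor:examples}
Let $\psi\in\cC^\gamma$ and $0<\beta<\gamma<1$. Let $0<\nu<\alpha$ with $\nu\le\gamma$.
\begin{enumerate}
\item[(a)] Let $A\in\aA$ be $1$-periodic in time, and $a_N(t,x)=A(N^2t,Nx)$. Almost surely,
\[
 \sup_N\|u_{a_N}\|_{\cC_\fs^\nu}<\infty\;,\qquad \sup_NN^\beta\|u_{a_N}-u_{\bar A}\|_{L^\infty}<\infty\;.
\]
If $A$ is continuous, then also $\sup_NN^{\beta-\sigma}\|u_{a_N}-u_{\bar A}\|_{\cC_\fs^\sigma}<\infty$ for $0<\sigma<\beta$.
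\item[(b)] Let $A$ be a stationary ergodic field on $\R^2$ with the bounds of Assumption~\ref{a:main}, and let $a_\eps$ be the periodic extension of $A(\cdot/\eps)$ from $[0,1)^2$. Then $u_{a_\eps}\to u_{\bar A}$ in probability in $\cC_\fs^\nu$ if $\nu<\gamma$, and the fluxes converge too.
\item[(c)] Let $a_N$ take independent symmetric values, with a fixed law supported in $\aA$, on the $N^2$ squares of side $1/N$ in $\T^2$. Then $\|u_{a_N}-u_{\bar A}\|_{L^\infty}=O_\P(N^{-\beta})$.
\item[(d)] In (a), suppose that $A$ does not depend on time and that $\div(Ae_i)\ne0$ for some $i$. For $g\equiv1$ and $\psi=0$, the error $\|u_{a_N}-u_{\bar A}\|_{L^2}$ is not $O_\P(N^{-1})$.
\end{enumerate}
\end{cor}

Some restrictions remain.
\begin{enumerate}
\item We work on the torus, and the flux converges in a space-time norm. For periodic $C^3$ coefficients, \cite{CFX} obtains its convergence at fixed positive times.
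\item The function $g$ is bounded, as in the proof of \cite{CFX}. For a general $g\in C^3$, truncating $g$ gives convergence up to the explosion time of the limit.
\item Parts (a) and (d) determine the exponent of the error for Lipschitz data, but not its logarithmic correction.
\end{enumerate}

For constant coefficients, gPAM was solved locally in \cite{GIP,Hairer} and globally in \cite{CFW,SZZ}. Periodic homogenisation of renormalised equations was first carried out for $\phi^4_2$ and $P(\phi)_2$ in \cite{HS1,CX1}. After \cite{CFX}, Chen and Xu \cite{CX2} developed a calculus for symmetric, time independent, H\"older continuous periodic coefficients, assuming convergence of the stochastic objects. Hairer and Singh \cite{HS2} treated space-time periodic coefficients with H\"older continuous derivatives, with a small algebraic rate. These two works also cover gradient nonlinearities and $\phi^4_3$, and \cite{HS2} describes the counterterms explicitly; we do not address those questions. All of them require periodic and H\"older continuous coefficients. For random coefficients, \cite{CR} homogenises linear equations, and \cite{CS} renormalises equations whose coefficients are correlated with the noise. To our knowledge, neither the construction of gPAM for measurable coefficients nor its stochastic homogenisation was known.

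Several of our tools come from earlier work. The flow transformation is due to Doss \cite{Doss} and Sussmann \cite{Sussmann}; for $g(u)=u$ it is the transformation of Hairer and Labb\'e \cite{HL}. Integrating by parts and treating the linear flux as part of the noise are ideas of \cite{CFX}. Our product estimate is a quantitative parabolic form of the div-curl lemma \cite{MT}, in spaces of the type introduced in \cite{KY}. Adding a forward and a backward solution is in the spirit of the Lyons--Zheng decomposition \cite{LZ}. The $L^\infty$ bound by comparison with solutions started from constants is the argument of Esquivel and Schwarzfischer \cite{ES}.

\subsection*{Remarks on homogenisation and renormalisation}

Theorem~\ref{thm:main}(ii) allows any relation between $\delta_n$ and the scale on which $a_n$ oscillates. The limit $a$ may itself be merely measurable. For such $a$, the function $C_a^{(\delta)}$ can be unbounded even for fixed $\delta$, and the solution is only guaranteed a small H\"older exponent. Nevertheless, this one counterterm suffices.

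\subsection*{Notations and definitions}

We regard functions on a torus as periodic functions on $\R^2$, and write $z=(t,x)$ and $|z|_\fs=|t|^{1/2}+|x|$. The space $\cC_\fs^\nu$ consists of bounded functions that are $\nu$-H\"older for $|\cdot|_\fs$. Repeated indices $i\in\{1,2\}$ are summed. We write $\lL=\lL_a$ and fix exponents
\[
 0<4\kappa<\nu<\alpha\;.
\]
Constants may depend on these, and on $\lambda,C_\alpha,T$, the mollifiers and $\|g\|_{C^3}$, but not otherwise on $a$.

\paragraph{Function spaces.} Let $M^\infty=L^\infty$, and for $r=1,2$ define the Morrey norms
\[
 \|f\|_{M^r}^r=\sup_{z,\ \rho\le1}\rho^{-2-2\nu}\int_{Q_\rho(z)}|f|^r\;.
\]
With the space-time Littlewood--Paley blocks $\Delta_j$ of Appendix~\ref{sec:para}, set
\[
 \|f\|_{B_r^s}=\sup_{j\ge-1}2^{js}\|\Delta_jf\|_{M^r}\;,\qquad \|v\|_\vV=\|v\|_{\cC_\fs^\nu}+\|\nabla v\|_{M^2}\;.
\]
Right hand sides are measured in a strong space $\zZ_\rs=B_1^{-2\kappa}$ and a weak space $\zZ_\rw=B_2^{-1+2\kappa}$. The symbol $\bullet$ stands for either $\rs$ or $\rw$. A solution of a parabolic equation is always a distributional solution in $\vV$.

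\paragraph{Pairs.} A \emph{pair} $\bv=(v,q_v)$ consists of a bounded continuous function and a vector field such that $\nabla v,q_v\in M^2$ and $\sD\bv:=\d_tv-\div q_v\in M^1$. The basic example is $Jv:=(v,a\nabla v)$, for which $\sD Jv=(\d_t-\lL)v$. We define the symmetric bilinear form
\[
 \Gamma(\bv,\bw)=\tfrac12\big(\nabla v\cdot q_w+\nabla w\cdot q_v\big)
\]
and the seminorms and norms
\begin{gather*}
 [\bv]_\rs=\|(\nabla v,q_v)\|_{B_2^{-\kappa}}+\|\d_tv\|_{B_2^{-1-\kappa}}\;,\qquad
 [\bv]_\rw=\|(\nabla v,q_v)\|_{B_\infty^{-1+3\kappa}}+\|\d_tv\|_{B_\infty^{-2+3\kappa}}\;,\\
 |\bv|_\bullet=[\bv]_\bullet+\|\sD\bv\|_{\zZ_\bullet}\;,\qquad \|\bv\|_\bullet=\|v\|_{\cC_\fs^\nu}+|\bv|_\bullet\;.
\end{gather*}
None of these involves $a$. By \eqref{e:embedding}, each weak norm is bounded by a multiple of the corresponding strong one. On a time interval, $\|\cdot\|_{B_r^s}$, $[\cdot]_\bullet$ and $|\cdot|_\bullet$ denote infima over extensions to all times, where functions are extended within $M^1$ and pairs by pairs. Every product that we estimate in these norms is an ordinary pointwise product. Hence bilinear estimates on $\R\times\R^2$ hold on intervals too.

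\subsection*{Organisation of the article}

Section~\ref{sec:overview} derives the identities on which the proof rests. Section~\ref{sec:solution} contains the deterministic estimates for the solution. Section~\ref{sec:flux} treats the flux and the limit at fixed $\delta$. Section~\ref{sec:stochastic} bounds the stochastic terms, and Section~\ref{sec:examples} proves Corollary~\ref{cor:examples}. The appendices contain the linear theory, the two-scale expansion and the facts needed about the spaces $B_r^s$.

\section{Overview of the strategy}\label{sec:overview}

For measurable $a$, the field $X=X_a^{(\delta)}$ has only a small H\"older exponent, and there is no pointwise bound on the gradient of the Green's function. However, $X$ keeps almost one derivative when increments are measured in $M^2$. Products of two gradients then belong to spaces built on $M^1$, and the Nash--Moser theory is just enough to invert $\d_t-\lL$ on these.

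We first remove $\xi$ from the equation. Let $\varphi(w,c)$ be the flow of $g$, so that $\d_w\varphi=g(\varphi)$ and $\varphi(0,c)=c$. Then
\[
 \varphi_c=\exp\int_0^wg'(\varphi(r,c))\,{\rm d}r\;,\qquad g(\varphi)=\varphi_c\,g(c)\;,\qquad \varphi_{wc}=g'(\varphi)\varphi_c\;.
\]
Let $(\d_t-\lL)W=\xi$. By the chain rule \eqref{e:chain}, $u=\varphi(W,v)$ solves
\begin{equation}\label{e:u}
 (\d_t-\lL)u=g(u)\big(\xi-Cg'(u)\big)
\end{equation}
provided that
\begin{equation}\label{e:v_pre}
 (\d_t-\lL)v=h_0\,\Gamma(Jv,Jv)+h_1\,\Gamma(JW,Jv)+h_2\,\big(\Gamma(JW,JW)-C\big)\;.
\end{equation}
Here the functions
\[
 h_0=\frac{\varphi_{cc}}{\varphi_c}=\int_0^w\big(g''(\varphi)\varphi_c\big)(r,c)\,{\rm d}r\;,\qquad h_1=2g'(\varphi)\;,\qquad h_2=g'(\varphi)g(c)
\]
are evaluated at $(W,v)$.

The difficulty is the second term of \eqref{e:v_pre}: $\nabla W$ has negative regularity, and $\nabla v$ has no positive regularity to compensate. For smooth pairs, one has
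\begin{equation}\label{e:divcurl}
 2\Gamma(\bv,\bw)=\div(vq_w+wq_v)-\d_t(vw)+v\,\sD\bw+w\,\sD\bv\;.
\end{equation}
This controls the resonant part of $\Gamma(\bv,\bw)$ when $\sD\bv$ and $\sD\bw$ are better than $B_2^{-1}$. But $\sD JX=\Pi_0^\perp\xi$ just fails to be so. We therefore introduce the bounded mean zero solution $Y$ of the backward equation $-\d_tY-\div(a^\sT\nabla Y)=\Pi_0^\perp\xi$, and the pair
\[
 \bS=\big(X+Y,\ a\nabla X-a^\sT\nabla Y\big)\;.
\]
The two copies of $\xi$ cancel in $\sD\bS$, and $\nabla Y\cdot a\nabla v=\nabla v\cdot a^\sT\nabla Y$. Hence
\begin{equation}\label{e:key}
 \sD\bS=0\;,\qquad \Gamma(JX,Jv)=\Gamma(\bS,Jv)\quad\text{for every }v\;.
\end{equation}
After replacing $JX$ by $\bS$, we can solve \eqref{e:v_pre} by iteration with constants independent of $a$. The limit $\delta\to0$ is then uniform in $a$, so it can be exchanged with any $H$-limit.

For the rate, we prove that the nonlinearity is Lipschitz in the weak norms. These require only slightly more than $L^\infty$ control of functions and $B_\infty^{-1}$ control of fluxes. In such norms the linear homogenisation error is almost of order $\eps$.

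\section{Uniform boundedness and stability of the solution}\label{sec:solution}

This section is deterministic. The data are $a\in\aA$, $\xi\in L^\infty(\T^2)$, $C\in M^1$ and $\psi\in\cC^\nu$, and $u$ is the solution of \eqref{e:u} with $u(0)=\psi$ given by Lemma~\ref{lem:classical}.

\subsection{Setting up the fixed point problem}

Define $X$, $Y$ and $\bS$ as above, using Lemma~\ref{lem:linear}(b) for $a$ and $a^*$. The enhanced noise and its norms on $[0,T+1]$ are
\begin{gather*}
 \Upsilon=(JX,\bS,Z)\;,\qquad Z=\Gamma(JX,JX)-C\;,\\
 \|\Upsilon\|_\bullet=\|X\|_{\cC_\fs^\nu}+[JX]_\bullet+|\bS|_\bullet+\|Z\|_{\zZ_\bullet}\;.
\end{gather*}
We use the same norms for any triple of two pairs and a function. The \emph{size} of the data is
\begin{equation}\label{e:size}
 |\Pi_0\xi|+\|\Upsilon\|_\rs+\|\psi\|_{\cC^\nu}\;.
\end{equation}

We work on \emph{windows} $[s,s+\ell^2]$, where $s\in[0,T]$ and $\ell=2^{-n}\le1$. On a window we compose all objects with $(t,x)\mapsto(s+\ell^2t,\ell x)$, multiply vector fields by $\ell$, and multiply $\xi$, $C$ and $Z$ by $\ell^2$. This preserves \eqref{e:nash} and all the equations, and maps the window to $[0,1]$. We keep the same names for the rescaled objects. On $[0,1]$, let $V$ solve $(\d_t-\lL)V=0$ with $V(0)=X(0)$, and set
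\[
 W=X-V+t\,\Pi_0\xi\;,\qquad \bU=\bS-JV\;,\qquad \widetilde Z=Z-2\Gamma(\bS,JV)+\Gamma(JV,JV)\;.
\]
Then $(\d_t-\lL)W=\xi$ and $W(0)=0$. For $\Xi=(JW,\bU,\widetilde Z)$ and a pair $\bv$, define
\[
 \nN(\Xi,\bv)=h_0(W,v)\,\Gamma(\bv,\bv)+h_1(W,v)\,\Gamma(\bU,\bv)+h_2(W,v)\,\widetilde Z\;.
\]
By \eqref{e:key}, equation \eqref{e:v_pre} becomes
\begin{equation}\label{e:v}
 (\d_t-\lL)v=\nN(\Xi,Jv)\;,\qquad v(0)=u(0)\;.
\end{equation}
Objects built from a second set of data $(\bar a,\bar\xi,\bar C,\bar\psi)$ carry a bar. We always assume $\Pi_0\bar\xi=\Pi_0\xi$.

\begin{thm}\label{thm:det}
Let both sets of data have size at most $K$, and let $\fd=\|\psi-\bar\psi\|_{\cC^\nu}+\|\Upsilon-\bar\Upsilon\|_\rw$. The following bounds hold on $[0,T]\times\T^2$.
\begin{enumerate}
\item[(a)] $\|u\|_{\cC_\fs^\nu}\lesssim_K1$.
\item[(b)] If $\bar a=a$, then $\|u-\bar u\|_{\cC_\fs^\nu}\lesssim_K\fd$.
\item[(c)] Let $\bar a$ be constant, let $a$ be $\eps$-close to $\bar a$, and let $2\nu<\gamma<1$. Suppose the barred data also have size at most $K$ when $\nu$ is replaced by $\gamma$ in all definitions. Then $\|u-\bar u\|_{\cC_\fs^\nu}\lesssim_K\fd+\eps^{\gamma-2\nu}$.
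\end{enumerate}
\end{thm}

\subsection{Preliminary lemmas}

Let $f\circ h=\sum\Delta_if\,\Delta_jh$, where the sum is over $i,j\ge0$ with $|i-j|\le1$. Define
\[
 \Gamma_0(\bv,\bw)=\Gamma(\bv,\bw)-\tfrac12\big(v\circ\sD\bw+w\circ\sD\bv\big)\;.
\]

\begin{lem}\label{lem:divcurl}
For pairs on $\R\times\R^2$,
\[
 \|\Gamma_0(\bv,\bw)\|_{\zZ_\bullet}\lesssim[\bv]_\bullet[\bw]_\rs\;,\qquad \|\Gamma(\bv,\bw)\|_{\zZ_\bullet}\lesssim|\bv|_\bullet|\bw|_\rs\;.
\]
Moreover, $\|v\|_{B_2^{1-\kappa}}\lesssim\|v\|_{L^\infty}+[\bv]_\rs$ when all norms are taken on the time interval $[0,1]$.
\end{lem}

\begin{proof}
By \eqref{e:high}, for $j\ge0$,
\begin{equation}\label{e:blocks}
 \|\Delta_jv\|_{M^2}\lesssim2^{-j(1-\kappa)}[\bv]_\rs\;,\qquad \|\Delta_jv\|_{L^\infty}\lesssim2^{-3\kappa j}[\bv]_\rw\;.
\end{equation}
Expand $\Gamma(\bv,\bw)=\sum_{i,j}\Gamma(\Delta_i\bv,\Delta_j\bw)$; the square partial sums converge in $L^1_{\rm loc}$. The terms with $|i-j|\ge2$ form para-products, and only three other terms have $i=-1$ or $j=-1$. By Lemma~\ref{lem:bony}, these contributions are bounded from $B_2^{-\kappa}\times B_2^{-\kappa}$ to $\zZ_\rs$, and from $B_\infty^{-1+3\kappa}\times B_2^{-\kappa}$ to $\zZ_\rw$.

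Apply \eqref{e:divcurl} to each remaining term. Their contribution to $2\Gamma_0$ is
\[
 \div\big(v\circ q_w+w\circ q_v\big)-\d_t(v\circ w)\;.
\]
By \eqref{e:blocks} and Lemma~\ref{lem:bony}, the two brackets are bounded in $B_1^{1-2\kappa}$ and $B_1^{2-2\kappa}$ by $[\bv]_\rs[\bw]_\rs$. They are bounded in $B_2^{2\kappa}$ and $B_2^{1+2\kappa}$ by $[\bv]_\rw[\bw]_\rs$. This proves the first estimate. The same two facts give
\[
 \|v\circ\sD\bw\|_{B_1^\kappa}\lesssim[\bv]_\rw\|\sD\bw\|_{\zZ_\rs}\;,\qquad \|w\circ\sD\bv\|_{B_1^\kappa}\lesssim[\bw]_\rs\|\sD\bv\|_{\zZ_\rw}\;.
\]
Since $B_1^\kappa\subset\zZ_\rs\subset\zZ_\rw$, the second estimate follows.

For the last claim, take an extension of $\bv$. Its seminorm $[\bv]_\rs$ bounds $v-\Delta_{-1}v$ in $B_2^{1-\kappa}\subset L^\infty$, and it bounds the first derivatives of $\Delta_{-1}v$. Thus $\Delta_{-1}v$ is bounded on $[-1,2]$ by the right hand side of the claim. Multiplying it by a cutoff in time gives the required extension of $v$.
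\end{proof}

In the rest of this subsection, norms of rescaled objects are taken on $[0,1]$.

\begin{lem}\label{lem:N}
Let $\|\Xi\|_\rs,\|\bar\Xi\|_\rs\le\eta\le1$. Suppose $\|\bv\|_\rs+\|(\nabla v,q_v)\|_{M^2}\le R$, and likewise for $\bar\bv$. Then
\[
 \|\nN(\Xi,\bv)\|_{\zZ_\rs}\lesssim_R\eta\;,\qquad
 \|\nN(\Xi,\bv)-\nN(\bar\Xi,\bar\bv)\|_{\zZ_\rw}\lesssim_R\|\Xi-\bar\Xi\|_\rw+\eta\,\|\bv-\bar\bv\|_\rw\;.
\]
\end{lem}

\begin{proof}
For bounded $w$, uniformly in $c$, the functions $h_1,h_2$ are bounded in $C^2$, while $|\d_wh_0|\lesssim1$ and $|h_0|+|\d_ch_0|\lesssim|w|$. Write $H_k=h_k(W,v)$. By Lemma~\ref{lem:divcurl}, we have $\|W\|_{B_2^{1-\kappa}}\lesssim\eta$ and $\|v\|_{B_2^{1-\kappa}}\lesssim R$. Using \eqref{e:increments}, we get for $k=1,2$, with constants depending on $R$,
\begin{align*}
 \|H_0\|_{B_2^{1-\kappa}}+\|H_0\|_{L^\infty}&\lesssim\eta\;,& \|H_0-\bar H_0\|_{L^\infty}&\lesssim\|W-\bar W\|_{L^\infty}+\eta\|v-\bar v\|_{L^\infty}\;,\\
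 \|H_k\|_{B_2^{1-\kappa}}+\|H_k\|_{\cC_\fs^\nu}&\lesssim1\;,& \|H_k-\bar H_k\|_{\cC_\fs^\nu}&\lesssim\|W-\bar W\|_{\cC_\fs^\nu}+\|v-\bar v\|_{\cC_\fs^\nu}\;.
\end{align*}
Also $\|\Gamma(\bv,\bv)\|_{M^1}\le R^2$, and $\|\Gamma(\bU,\bv)\|_{\zZ_\rs}+\|\widetilde Z\|_{\zZ_\rs}\lesssim_R\eta$ by Lemma~\ref{lem:divcurl}. Since $M^1\subset\zZ_\rs$, the first bound follows from the first estimate in \eqref{e:products}. The same facts control the three terms of the difference that contain $H_k-\bar H_k$. The other terms are
\[
 \bar H_0\,\Gamma(\bv-\bar\bv,\bv+\bar\bv)+\bar H_1\big(\Gamma(\bU-\bar\bU,\bv)+\Gamma(\bv-\bar\bv,\bar\bU)\big)+\bar H_2\big(\widetilde Z-\overline{\widetilde Z}\big)\;.
\]
They are bounded by Lemma~\ref{lem:divcurl} with $\bullet=\rw$ and the second estimate in \eqref{e:products}.
\end{proof}

Suppose $(\d_t-\bar\lL)\bar w=f$ on $[0,1]$, and let $w$ solve $(\d_t-\lL)w=f$ with $w(0)=\bar w(0)$. We define the \emph{discrepancy} $\disc(\bar w)=\|Jw-\bar J\bar w\|_\rw$, which vanishes if $\bar a=a$. Applying Lemma~\ref{lem:cauchy} to $v-w$, we obtain for any solution $v$
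\begin{equation}\label{e:disc}
 \|Jv-\bar J\bar w\|_\rw\lesssim\|v(0)-\bar w(0)\|_{\cC^\nu}+\|(\d_t-\lL)v-f\|_{\zZ_\rw}+\disc(\bar w)\;.
\end{equation}

\begin{prop}\label{prop:small}
For each $R$ there is $\eta_0>0$ with the following property. If $\|u(0)\|_{\cC^\nu}\le R$ and $\|\Xi\|_\rs\le\eta\le\eta_0$, then $u=\varphi(W,v)$ on $[0,1]$, where $v$ solves \eqref{e:v} and
\[
 \|v\|_\vV+\|Jv\|_\rs\lesssim_R1\;,\qquad \|\nN(\Xi,Jv)\|_{\zZ_\rs}+\|u-v_0\|_{\cC_\fs^\nu}\lesssim_R\eta\;.
\]
Here $v_0$ solves $(\d_t-\lL)v_0=0$ with $v_0(0)=u(0)$. If the barred data satisfy the same assumptions, then
\[
 \|Jv-\bar J\bar v\|_\rw+\|u-\bar u\|_{\cC_\fs^\nu}\lesssim_R\|u(0)-\bar u(0)\|_{\cC^\nu}+\|\Xi-\bar\Xi\|_\rw+\disc(\bar v)\;.
\]
\end{prop}

\begin{proof}
Define $v_{n+1}$ by $(\d_t-\lL)v_{n+1}=\nN(\Xi,Jv_n)$ and $v_{n+1}(0)=u(0)$. For small $\eta_0$, Lemmas~\ref{lem:N} and~\ref{lem:cauchy} give by induction that $\|v_n\|_\vV+\|Jv_n\|_\rs\lesssim1+R$, and then that
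\[
 \|v_{n+1}-v_n\|_\vV+\|J(v_{n+1}-v_n)\|_\rw\le\tfrac12\|J(v_n-v_{n-1})\|_\rw\;.
\]
So $v_n$ converges in $\vV$ to some $v$, and hence $\nN(\Xi,Jv_n)\to\nN(\Xi,Jv)$ in $M^1\subset\zZ_\rs$. Therefore $v$ solves \eqref{e:v} and $\|\nN(\Xi,Jv)\|_{\zZ_\rs}\lesssim_R\eta$. Lemma~\ref{lem:cauchy} gives the bound on $v$ and $\|v-v_0\|_{\cC_\fs^\nu}\lesssim_R\eta$. The function $\varphi(W,v)$ solves \eqref{e:u}, so it equals $u$. Moreover $\|\varphi(W,v)-\varphi(0,v)\|_{\cC_\fs^\nu}\lesssim_R\eta$.

For the difference, use \eqref{e:disc} with $\bar w=\bar v$ and Lemma~\ref{lem:N}, and absorb the term $\eta\|Jv-\bar J\bar v\|_\rw$. The bound on $u-\bar u$ follows because the first two derivatives of $\varphi$ are bounded for bounded $w$.
\end{proof}

\begin{lem}\label{lem:window}
If both sets of data have size at most $K$, then on every window
\[
 \|\Xi\|_\rs\lesssim_K\ell^{\nu-\kappa}\;,\qquad \|\Xi-\bar\Xi\|_\rw\lesssim_{K,\ell}\fd+\disc(\bar V)\;.
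\]
\end{lem}

\begin{proof}
By \eqref{e:scaling}, after rescaling, the quantities $|\Pi_0\xi|$, $[JX]_\rs$, $|\bS|_\rs$, $\|Z\|_{\zZ_\rs}$ and the H\"older seminorm of $X$ are all $O(K\ell^{\nu-\kappa})$. By the last part of Lemma~\ref{lem:cauchy}, so are $|JV|_\rs$ and $\|V-X(0)\|_{\cC_\fs^\nu}$. Together with Lemma~\ref{lem:divcurl}, this gives the first bound. By \eqref{e:disc}, we have $\|JV-\bar J\bar V\|_\rw\lesssim\fd+\disc(\bar V)$. The second bound now follows from Lemma~\ref{lem:divcurl} and bilinearity.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:det}}

We begin with an $L^\infty$ bound, following \cite{ES}. Let $u^c$ solve \eqref{e:u} from the constant value $c$ at time $s$. Then $u^c-c$ starts from $0$ and solves \eqref{e:u} with $g(c+\cdot)$ in place of $g$, and this function has the same $C^3$ norm. By Lemma~\ref{lem:window} and Proposition~\ref{prop:small}, there is $\ell_0=\ell_0(K)$ such that $|u^c-c|\le1$ on $[s,s+\ell_0^2]$, for all $c$ and all $s\le T$. Comparison with $c=\pm\|u(s)\|_{L^\infty}$ on successive windows (Lemma~\ref{lem:classical}) gives
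\[
 \|u\|_{L^\infty([0,T]\times\T^2)}\le M:=K+1+T\ell_0^{-2}\;.
\]

By the maximum principle and \eqref{e:nash}, the function $v_0$ of Proposition~\ref{prop:small} satisfies $\|v_0(1)\|_{\cC^\nu}\le C_0\|u(0)\|_{L^\infty}$. Put $R=K+C_0M+1$. Choose $\ell=\ell(K)$ so small that the proposition applies with this $R$ and gives $\|u-v_0\|_{\cC_\fs^\nu}\le1$. If the rescaled $\cC^\nu$ norm of $u$ is at most $R$ at the start of a window, it is at most $C_0M+1\le R$ at its end. Induction over consecutive windows proves (a).

By (a), after decreasing $\ell(K)$, Proposition~\ref{prop:small} applies to both solutions on every window. With Lemma~\ref{lem:window}, it gives on the window starting at $s$
\begin{equation}\label{e:window_difference}
 \|u-\bar u\|_{\cC_\fs^\nu}+\|Jv-\bar J\bar v\|_\rw+\|\Xi-\bar\Xi\|_\rw\lesssim_K\|u(s)-\bar u(s)\|_{\cC^\nu}+\fd+\disc(\bar V)+\disc(\bar v)\;.
\end{equation}
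The number of windows needed to cover $[0,T]$ depends only on $K$. Iterating \eqref{e:window_difference} proves (b).

For (c), apply (a) and Proposition~\ref{prop:small} to the barred data with $\gamma$ in place of $\nu$, decreasing $\ell(K)$ once more. The function $\bar v=\varphi(-\bar W,\bar u)$ does not depend on this choice of exponent. So $\bar v$ and $\bar V$ satisfy the assumptions of Lemma~\ref{lem:discrepancy}, up to a constant depending on $K$. By \eqref{e:scaling}, the rescaled field $a$ is $O(\eps/\ell)$-close to $\bar a$. Both discrepancies in \eqref{e:window_difference} are therefore $\lesssim_K\eps^{\gamma-2\nu}$, and we iterate as before. \qed

\section{Convergence of the flux}\label{sec:flux}

\begin{thm}\label{thm:flux}
In the setting of Theorem~\ref{thm:det}(b), for every $\zeta\in C_c^\infty((0,T))$,
\[
 \|\zeta\,a\nabla u\|_{B_2^{-\kappa}}\lesssim_{K,\zeta}1\;,\qquad \|\zeta\,(a\nabla u-a\nabla\bar u)\|_{\zZ_\rw}\lesssim_{K,\zeta}\fd\;.
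\]
\end{thm}

\begin{proof}
By a partition of unity, we may assume that $\zeta$ is supported in one window. There
\[
 a\nabla u=\varphi_w(W,v)\,a\nabla W+\varphi_c(W,v)\,a\nabla v\;.
\]
Each term has the form $kq$, where $k$ is bounded in $\cC_\fs^\nu$ and in $B_2^{1-\kappa}$, and $q$ is bounded in $B_2^{-\kappa}$. By \eqref{e:window_difference} and Theorem~\ref{thm:det}(b), we have $\|k-\bar k\|_{\cC_\fs^\nu}+\|q-\bar q\|_{\zZ_\rw}\lesssim_K\fd$. Now apply \eqref{e:products} to $kq$, $(k-\bar k)q$ and $\bar k(q-\bar q)$.
\end{proof}

It remains to homogenise the solution and its flux for fixed $\delta>0$. Let $(f_m)$ be the real trigonometric basis of $L^2(\T^2)$. Let $w_m$ be the bounded mean zero solution of $(\d_t-\lL)w_m=\Pi_0^\perp\varrho_\delta*f_m$. Then
\begin{equation}\label{e:C_series}
 C_a^{(\delta)}=\sum_m\Gamma(Jw_m,Jw_m)\;.
\end{equation}
Since $\|\varrho_\delta*f_m\|_{L^\infty}$ decays rapidly, Lemma~\ref{lem:linear}(b) shows that the series converges in $M^1$, uniformly in $a$.

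\begin{prop}\label{prop:fixed_delta}
Fix $\delta>0$, $\psi\in\cC^\nu$ and a realisation of $\xi$. Let $a_n$ $H$-converge to $a$. Then $u_n=u_{a_n}^{(\delta)}$ is bounded in $\cC_\fs^\nu$ and converges uniformly to $u_a^{(\delta)}$ on $[0,T]\times\T^2$. The fluxes converge weakly in $L^2$.
\end{prop}

\begin{proof}
On a fixed time interval, $w_m$ is approximated by the solution started from $0$ at a time $s\to-\infty$. By \eqref{e:decay} and the energy estimate, this holds uniformly in $a$, for the function and its gradient in $L^2$. So the functions $w_m$ associated with $a_n$, and their fluxes, converge weakly to those associated with $a$. By equicontinuity, the functions converge locally uniformly. The identity \eqref{e:divcurl} holds for $\bv=\bw=Jw_m$ by \eqref{e:chain}, so each term of \eqref{e:C_series} converges in distributions. Hence $C_{a_n}^{(\delta)}\to C_a^{(\delta)}$ weakly as measures, with a uniform bound in $M^1$.

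The right hand sides of \eqref{e:regularised} are thus bounded in $M^1$, and $u_n$ is bounded in $\vV$ by Lemma~\ref{lem:cauchy}. Along a subsequence, $u_n$ converges uniformly to some $u$. Extend $u_n$ to be constant in time before $0$ and after $T$. With a cutoff $\zeta$ equal to $1$ on $[0,T]$, set $F_n=\zeta g(u_n)(\xi^{(\delta)}-C_{a_n}^{(\delta)}g'(u_n))$, and define $F$ from $u$ and $a$ in the same way.

Then $F_n\to F$ in distributions. These functions have a common compact support and are bounded in $M^1\subset B_2^{-1+\nu}$, so $F_n\to F$ in $\zZ_\rw$. The smooth functions $F^{(k)}=\sum_{j\le k}\Delta_jF$ also converge to $F$ in $\zZ_\rw$. By Lemma~\ref{lem:cauchy}, for large $k$ and $n$, $u_n$ is close in $\vV$ to the solution with coefficient $a_n$, right hand side $F^{(k)}$ and initial value $\psi$. Let $n\to\infty$ using $H$-convergence, and then let $k\to\infty$. We find $(\d_t-\lL_a)u=F$ and $a_n\nabla u_n\rightharpoonup a\nabla u$. By uniqueness, $u=u_a^{(\delta)}$ and the whole sequence converges.
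\end{proof}

\section{Convergence of the enhanced stochastic terms}\label{sec:stochastic}

Let $\Upsilon=\Upsilon_a^{(\delta)}$ be the enhanced noise of $(a,\xi^{(\delta)},C_a^{(\delta)})$.

\begin{thm}\label{thm:stochastic}
For every $p<\infty$, the following hold uniformly in $a\in\aA$ and $\delta\in(0,1]$.
\begin{enumerate}
\item[(a)] $\E\|\Upsilon\|_\rs^p\lesssim1$.
\item[(b)] If $\bar\Upsilon$ is built from $a$ and a second mollifier at scale $\bar\delta\le\delta$, then $\E\|\Upsilon-\bar\Upsilon\|_\rw^p\lesssim\delta^{\theta p}$ for $0<\theta<1-\nu$.
\item[(c)] If $a$ is $\eps$-close to $\bar a$ and $\bar\Upsilon=\Upsilon_{\bar a}^{(\delta)}$, then $\E\|\Upsilon-\bar\Upsilon\|_\rw^p\lesssim\eps^{\theta p}$ for $0<\theta<1-2\nu$.
\item[(d)] For some $\theta>0$ independent of $p$, the bounds in (b) and (c) hold for $\|\Upsilon-\bar\Upsilon\|_\rs$.
\end{enumerate}
\end{thm}

We estimate the Wiener kernels. Let $H=L^2(\T^2)$ and $\sM f=\Pi_0^\perp\varrho_\delta*f$. Define $H$-valued functions $\bmm$ and $\bG$ by letting $\langle\bmm,f\rangle=\sM f$, and letting $\langle\bG,f\rangle$ be the bounded mean zero solution of $(\d_t-\lL)w=\sM f$. Then $X$ is the Wiener integral of $\bG$, and $Z$ is the double Wiener integral of $\Gamma(J\bG,J\bG)$. Here elements of $H$ are multiplied by the symmetric tensor product. Our norms and Lemmas~\ref{lem:divcurl} and~\ref{lem:bony} carry over unchanged to Hilbert space valued functions.

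Fix a cutoff $\zeta\in C_c^\infty(\R)$ equal to $1$ on $[0,T+1]$. We extend $\Upsilon$ by $(\zeta JX,\zeta\bS,\zeta^2Z)$, and set $\bg=\zeta J\bG$. Note that
\begin{equation}\label{e:defects}
 \sD(\zeta\bS)=\zeta'(X+Y)\;,\qquad \sD\bg=\zeta\bmm+\zeta'\bG\;.
\end{equation}

\begin{lem}\label{lem:kolmogorov}
Let $f$ be the single or double Wiener integral of a kernel $\bff$ on $\R\times\T^2$ that vanishes outside the support of $\zeta$. Let $r\in\{1,2,\infty\}$, $s'>s$ and $\nu<\nu'<1$. Then $\E\|f\|_{B_r^s}^p\lesssim\|\bff\|_{B_r^{s'}}^p$, where the second norm is defined with $\nu'$ in place of $\nu$.
\end{lem}

\begin{proof}
We may assume that $p$ is large and that $\bff$ has norm $1$. For $r=1,2$, Minkowski's inequality and Gaussian hypercontractivity give, for each cylinder,
\[
 \E\Big(\rho^{-2-2\nu}\int_{Q_\rho}|\Delta_jf|^r\Big)^{p/r}\lesssim\Big(\rho^{-2-2\nu}\int_{Q_\rho}\|\Delta_j\bff\|^r\Big)^{p/r}\lesssim\rho^{2(\nu'-\nu)p/r}2^{-js'p}\;.
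\]
It suffices to consider dyadic $\rho$ and $O(\rho^{-4})$ cylinders per unit time. At time distance $D\ge1$ from the support, $\Delta_j\bff$ decays faster than any power of $2^jD$. So we can multiply by $2^{jsp}$ and sum over cylinders and over $j$. For $r=\infty$, use instead Bernstein's inequality $\|\Delta_jf\|_{L^\infty}^p\lesssim2^{4j}\int_{\R\times\T^2}|\Delta_jf|^p$.
\end{proof}

\subsection{The free field and the linear flux}

The function $\Delta_j(\zeta\sM f)(t,\cdot)$ only involves spatial frequencies $O(2^j)$ of $\sM f$. Let $n_j$ be the supremum over $t$ of the norm of $f\mapsto\Delta_j(\zeta\sM f)(t,\cdot)$ on $H$. By Bernstein's inequality,
\begin{equation}\label{e:noise_blocks}
 \|\Delta_j(\zeta\bmm)\|_{L^\infty}\lesssim2^jn_j\;,\qquad n_j\lesssim1\;.
\end{equation}
In case (b) of the theorem, the same holds for $\bmm-\bar\bmm$ with $n_j\lesssim(2^j\delta)^\theta$.

\begin{lem}\label{lem:free}
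We have $\|\bG\|_{\cC_\fs^\nu}+[\bg]_\rs\lesssim1$.
\end{lem}

\begin{proof}
Let $\|f\|_H\le1$. For $k\ge0$, let $\mu_k=4^k-1$ and
\[
 R_kf(t)=\int_{-\infty}^te^{-\mu_k(t-s)}P_{s,t}\sM f\,{\rm d}s\;,
\]
where $P_{s,t}$ is the evolution operator of $\d_t-\lL$. Thus $(\d_t-\lL+\mu_k)R_kf=\sM f$ and $R_0f=\langle\bG,f\rangle$. By \eqref{e:decay},
\[
 \|R_kf\|_{L^\infty}\lesssim2^{-k}\;,\qquad \sup_t\|R_kf(t)\|_H\lesssim4^{-k}\;.
\]
So $w=(R_k-R_{k+1})f$ satisfies $|w|\lesssim2^{-k}$ and $|(\d_t-\lL)w|\lesssim2^k$. Lemma~\ref{lem:linear}(a), applied after rescaling by $\ell=2^{-k}$, bounds its $\nu$-H\"older seminorm by $2^{-k(1-\nu)}$. These bounds are pointwise and uniform in $f$, so they hold for the $H$-valued kernel $\bG_k$ of $R_k-R_{k+1}$. Summing over $k$ gives $\|\bG\|_{\cC_\fs^\nu}\lesssim1$.

Apply Caccioppoli's inequality \eqref{e:caccioppoli} to the coordinates of $\bG_k$ in an orthonormal basis, and sum. With $c=\bG_k(z)$ and $\rho\le1$, we get
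\[
 \int_{Q_\rho(z)}\|\nabla\bG_k\|^2\lesssim\int_{Q_{2\rho}(z)}\rho^{-2}\|\bG_k-c\|^2+\|\bG_k-c\|\,\|(\d_t-\lL)\bG_k\|\lesssim\rho^{2+2\nu}+\rho^4\;.
\]
Hence $\|\nabla\bG_k\|_{M^2}\lesssim1$.

Now fix $j\ge0$. The energy estimate gives $\int_t^{t+4^{-j}}\|\nabla R_jf\|_H^2\lesssim2^{-4j}$ for every $t$. So the averages of $|\nabla R_jf|$ over cylinders of radius $2^{-j}$ are bounded. By \eqref{e:average}, $\Delta_j(\zeta\nabla R_jf)$ and $\Delta_j(\zeta a\nabla R_jf)$ are bounded pointwise, uniformly in $f$, and so are their kernels. Writing $R_0=\sum_{k<j}(R_k-R_{k+1})+R_j$, we conclude that
\[
 \|\Delta_j(\zeta\nabla\bG,\zeta a\nabla\bG)\|_{M^2}\lesssim2+j\;.
\]
For $j=-1$ the same argument applies with $R_0$ alone. Finally, the bound on $\d_t(\zeta\bG)$ follows from \eqref{e:defects} and \eqref{e:noise_blocks}.
\end{proof}

From now on, let $d=\delta^\theta$ in case (b) and $d=\eps^\theta$ in case (c).

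\begin{lem}\label{lem:free_difference}
In both cases, $\|\bG-\bar\bG\|_{\cC_\fs^\nu}+[\bg-\bar\bg]_\rw\lesssim d$.
\end{lem}

\begin{proof}
We may assume $d\le1$. Let $\|f\|_H\le1$, $w=\langle\bG,f\rangle$ and $\bar w=\langle\bar\bG,f\rangle$. All the norms are of supremum type, so it suffices to prove
\begin{equation}\label{e:scalar_difference}
 \|w-\bar w\|_{\cC_\fs^\nu}+\|a\nabla w-\bar a\nabla\bar w\|_{B_\infty^{\nu-1}}\lesssim d\;.
\end{equation}
For a time independent $h$, we have $\int_{B(x,\rho)}|\Delta_jh|^2\lesssim\min(1,4^j\rho^2)\|\Delta_jh\|_H^2$. Hence
\begin{equation}\label{e:L2_Morrey}
 \|\Delta_jh\|_{M^2}\lesssim2^{j\nu}\|\Delta_jh\|_H\;.
\end{equation}
In case (b), this gives $\|(\sM-\bar\sM)f\|_{B_2^{-\nu-\theta}}\lesssim\delta^\theta$. Since $\nu+\theta<1$, Lemma~\ref{lem:linear}(b) yields $\|w-\bar w\|_\vV\lesssim\delta^\theta$, which implies \eqref{e:scalar_difference}.

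In case (c), $\bar w$ is time independent and bounded in $H^2(\T^2)$, hence in $B_2^{2-\nu}$ by \eqref{e:L2_Morrey}. By Lemma~\ref{lem:twoscale}, the function $w_1=\gG(\d_t-\bar\lL+1)\bar w$ satisfies \eqref{e:scalar_difference} in place of $w$. The difference $w-w_1$ has zero spatial mean and solves $(\d_t-\lL)(w-w_1)=w_1-\bar w$. So $\|w-w_1\|_\vV\lesssim d$ by Lemma~\ref{lem:linear}(b).
\end{proof}

\subsection{The Wick ordered term}

\begin{lem}\label{lem:wick}
We have $\|\Gamma(\bg,\bg)\|_{\zZ_\rs}\lesssim1$ and $\|\Gamma(\bg,\bg)-\Gamma(\bar\bg,\bar\bg)\|_{\zZ_\rw}\lesssim d$.
\end{lem}

\begin{proof}
We first show that for every bounded $H$-valued function $\bff$ on $\R\times\T^2$,
\begin{equation}\label{e:resonance}
 \big\|\Delta_k\big(\bff\otimes\Delta_j(\zeta\bmm)\big)\big\|_{M^2}\lesssim2^kn_j\|\bff\|_{M^2}\;.
\end{equation}
By the definition of $n_j$, for every $s$ and every $B\in L^2(\T^2;H)$,
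\[
 \Big\|\int_{\T^2}B(y)\otimes\Delta_j(\zeta\bmm)(s,y)\,{\rm d}y\Big\|\le n_j\|B\|_{L^2(\T^2;H)}\;.
\]
The kernel $\chi_k$ of $\Delta_k$ satisfies $|\chi_k(t,x)|\lesssim\omega_1(t)\omega_2(x)$, where
\[
 \omega_1(t)=4^k(1+4^k|t|)^{-10}\;,\qquad \omega_2(x)=4^k(1+2^k|x|)^{-10}\;.
\]
Take $B(y)=\sum_{m\in\Z^2}\chi_k(t-s,x-y+m)\,\bff(s,y)$. The periodisation of $\omega_2$ is $O(4^k)$, so
\[
 \|B\|_{L^2(\T^2;H)}\lesssim2^k\omega_1(t-s)\Big(\int_{\R^2}\omega_2(x-y)\|\bff(s,y)\|^2\,{\rm d}y\Big)^{1/2}\;.
\]
Integrating in $s$ and using the Cauchy--Schwarz inequality, we get the pointwise bound
\[
 \big\|\Delta_k\big(\bff\otimes\Delta_j(\zeta\bmm)\big)\big\|^2\lesssim4^kn_j^2\,(\omega_1\omega_2)*\|\bff\|^2\;.
\]
As $\omega_1\omega_2$ is bounded in $L^1$, this proves \eqref{e:resonance}. The proof also applies to $\bmm-\bar\bmm$.

By \eqref{e:defects},
\[
 \Gamma(\bg,\bg)=\Gamma_0(\bg,\bg)+(\zeta\bG)\circ(\zeta'\bG)+(\zeta\bG)\circ(\zeta\bmm)\;.
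\]
The first two terms satisfy both claimed estimates by Lemmas~\ref{lem:divcurl}, \ref{lem:free} and~\ref{lem:free_difference}. In the $k$-th block of the third term, only the blocks $j\ge k-O(1)$ of the factors contribute. By \eqref{e:blocks} and \eqref{e:resonance}, its $M^2$ norm is at most a constant times
\[
 2^k\sum_{j\ge k-O(1)}2^{-j(1-\kappa)}\lesssim2^{k\kappa}\;.
\]
So this term is bounded in $B_2^{-\kappa}\subset\zZ_\rs$. Its difference is
\[
 \big(\zeta(\bG-\bar\bG)\big)\circ(\zeta\bmm)+(\zeta\bar\bG)\circ\big(\zeta(\bmm-\bar\bmm)\big)\;.
\]
In the same way, the $k$-th block of the first term is $O(d\,2^{k(1-\nu)})$ in $M^2$. The second term vanishes in case (c), and in case (b) its $k$-th block is $O(\delta^\theta2^{k(\kappa+\theta)})$. Both bounds are $O(d\,2^{k(1-2\kappa)})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stochastic}]
The field $Y$ is the time reversal of the field $X$ for $a^*$. Hence Lemmas~\ref{lem:free}--\ref{lem:wick} and \eqref{e:defects} give (a), (b) and (c) for the kernels of all components of $(\zeta JX,\zeta\bS,\zeta^2Z)$. The conditions on $(\kappa,\nu,\theta)$ are open. We may therefore use these bounds with a slightly larger $\nu$, and with $\kappa$ slightly smaller in (a) and slightly larger in (b) and (c). Lemma~\ref{lem:kolmogorov} then gives the moment bounds.

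For (d), consider the kernel of a component of $\Upsilon-\bar\Upsilon$ that is measured in $B_r^s$. By (a), it is bounded in $B_r^{s'}$ for some $s'>s$ and $\nu'>\nu$. By (b) or (c), used with small $\nu$ and $\kappa$, its $j$-th block is also $O(2^{4j}d)$ pointwise. Take a geometric mean of the two bounds and apply Lemma~\ref{lem:kolmogorov}.
\end{proof}

\section{Periodic and random coefficients}\label{sec:examples}

\begin{proof}[Proof of Corollary~\ref{cor:examples}(a)]
Let $\Phi_i$ be the periodic mean zero solution of $\d_t\Phi_i=\div A(e_i+\nabla\Phi_i)$, so that $\bar Ae_i$ is the mean of $A(e_i+\nabla\Phi_i)$. It is bounded by \eqref{e:nash}. Take $\phi_i=N^{-1}\Phi_i(N^2t,Nx)$ in \eqref{e:close}. Then $b_i$ is periodic at scale $1/N$ with mean zero, so $\Delta_jb_i=0$ unless $2^j\gtrsim N$. For such $j$, \eqref{e:average} and Caccioppoli's inequality for $x_i+\phi_i$ give $\|\Delta_jb_i\|_{L^\infty}\lesssim2^j/N$. The homogenised matrix of $A^*$ is $\bar A^\sT$, as one sees by testing each corrector equation with the adjoint corrector. Hence $a_N$ is $O(1/N)$-close to $\bar A$.

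Let $\Upsilon_N^n$ and $\bar\Upsilon^n$ be the enhanced noises of $a_N$ and $\bar A$ with $\delta=2^{-n}$. By Theorem~\ref{thm:stochastic}(d) with large $p$ and the Borel--Cantelli lemma, there are $\theta>0$ and an almost surely finite $K$ such that for all $n\ge N$,
\[
 \|\Upsilon_N^{n+1}-\Upsilon_N^n\|_\rs+\|\bar\Upsilon^{n+1}-\bar\Upsilon^n\|_\rs\le K2^{-n\theta}\;,\qquad \|\Upsilon_N^N-\bar\Upsilon^N\|_\rs\le K\;.
\]
So all these noises are bounded almost surely, and $\bar\Upsilon^n$ is also bounded with $\gamma$ in place of $\nu$. Theorem~\ref{thm:det}(a), with $n\to\infty$, gives the first claim.

Next choose $\nu$ with $\beta<\gamma-2\nu$. Theorem~\ref{thm:stochastic}(c) gives $\|\Upsilon_N^N-\bar\Upsilon^N\|_\rw=O(N^{-\beta})$ almost surely. Hence $\|\Upsilon_N^n-\bar\Upsilon^n\|_\rw=O(N^{-\beta})$ uniformly in $n\ge N$, and Theorem~\ref{thm:det}(c) gives the second claim. If $A$ is continuous, the first claim holds with $\nu=\beta$, and the third follows by interpolation.
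\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}(b)]
Almost surely, $A(\cdot/\eps)$ $H$-converges to $\bar A$ on bounded sets \cite[Chapter~7]{JKO}. Since $H$-convergence is local, $a_\eps$ does so on $\T^2$. Apply Theorem~\ref{thm:main}(ii) conditionally on $A$. The solution $u_{a_\eps}$ is well defined on the product probability space because the convergence in (i) is uniform in $a$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}(c)]
Let $A$ be the checkerboard with unit squares on $\R^2$. Its correctors $\Phi_i$ satisfy $A(e_i+\nabla\Phi_i)=\bar Ae_i+\nabla^\perp\Sigma_i$, where $\Sigma_i$ is a corrector of the checkerboard $A/\det A$. For symmetric planar fields with finite range of dependence, \cite[Theorem~4.1]{AKM} shows that correctors grow logarithmically: after subtracting constants, for every $p$,
\[
 \E\|(\Phi_i,\Sigma_i)\|_{L^2(B(x,1))}^p\lesssim_p\log^{p/2}(2+|x|)\;.
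\]
By \eqref{e:nash} and a union bound, their supremum on $B(0,2N)$ is $O_\P(N^s)$ for every $s>0$.

Take a smooth partition of unity $(\zeta_k)$ on $\T^2$, subordinate to finitely many squares of side $1/2$. For $N\ge4$, the restriction of $a_N$ to each square has the law of a restriction of $A(N\cdot)$. So on the $k$-th square there are $\phi^k,\sigma^k$ of size $O_\P(N^{s-1})$ with $a_N(e_i+\nabla\phi^k)=\bar Ae_i+\nabla^\perp\sigma^k$. For $\phi=\sum\zeta_k\phi^k$ and $\sigma=\sum\zeta_k\sigma^k$, we get
\[
 a_N(e_i+\nabla\phi)=\bar Ae_i+\nabla^\perp\sigma+F\;,\qquad F=\sum_k\big(\phi^ka_N\nabla\zeta_k-\sigma^k\nabla^\perp\zeta_k\big)\;.
\]
By Lemma~\ref{lem:linear}(b), the mean zero solution of $-\lL_{a_N}w=\div F$ satisfies $\|w\|_\vV\lesssim\|F\|_{L^\infty}$. Taking $\phi_i=\phi+w$ shows that $a_N$ is $O_\P(N^{s-1})$-close to $\bar A$. Now apply Theorem~\ref{thm:main}(iii), conditionally on $a_N$, with an exponent in $(\beta,\gamma)$ and with $s$ small.
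\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}(d)]
The difference $D_N=u_{a_N}-u_{\bar A}$ is Gaussian, and
\[
 \E\|D_N\|_{L^2}^2=\sum_{k\in\Z^2}\|w_N^k-\bar w^k\|_{L^2}^2\;,
\]
where $w_N^k$ and $\bar w^k$ solve the two linear equations with right hand side $e^{2\pi{\rm i}k\cdot x}$ and zero initial value. We use the basic facts of two-scale convergence \cite{Allaire}. The gradient $\nabla(w_N^k-\bar w^k)$ two-scale converges to $\nabla\Phi_i(y)\,\d_i\bar w^k$. If $N(w_N^k-\bar w^k)$ is bounded in $L^2$ along a subsequence, any of its two-scale limits therefore equals $\Phi_i(y)\,\d_i\bar w^k$ plus a function of $(t,x)$. By lower semicontinuity and the explicit form of $\bar w^k$, for $k\ne0$,
\[
 \liminf_NN^2\|w_N^k-\bar w^k\|_{L^2}^2\ge\int|\Phi_i(y)\,\d_i\bar w^k(t,x)|^2\,{\rm d}y\,{\rm d}x\,{\rm d}t\gtrsim|k|^{-4}\|k_i\Phi_i\|_{L^2}^2\;.
\]
The quadratic form $k\mapsto\|k_i\Phi_i\|_{L^2}^2$ is non-zero by assumption, so the sum over $k$ diverges. By Fatou's lemma, $N^2\E\|D_N\|_{L^2}^2\to\infty$. Since $\E\|D_N\|_{L^2}^4\le3(\E\|D_N\|_{L^2}^2)^2$, the Paley--Zygmund inequality shows that $N\|D_N\|_{L^2}$ is not bounded in probability.
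\end{proof}

\appendix

\section{Bounds for the linear equation}

Unless stated otherwise, the spatial period in the appendices is any number $L\ge1$, and constants do not depend on it. Solutions of $(\d_t-\lL)w=\div F+f$ satisfy Caccioppoli's inequality: for every constant $c$,
\begin{equation}\label{e:caccioppoli}
 \int_{Q_\rho}|\nabla w|^2\lesssim\int_{Q_{2\rho}}\rho^{-2}|w-c|^2+|F|^2+|w-c|\,|f|\;.
\end{equation}
For $L=1$ and $f$ with zero mean, the energy estimate, Poincar\'e's inequality and \eqref{e:nash} give
\begin{equation}\label{e:decay}
 \|P_{s,t}f\|_{L^2}+(t-s)^{1/2}\|P_{s,t}f\|_{L^\infty}\lesssim e^{-c(t-s)}\|f\|_{L^2}
\end{equation}
for some $c>0$.

\begin{lem}\label{lem:linear}
Let $s>0$, $F\in M^2$ and $f\in B_2^{-1+s}$.
\begin{enumerate}
\item[(a)] The equation $(\d_t-\lL+1)w=\div F+f$ has a unique bounded solution on $\R\times\R^2$, denoted by $\gG(\div F+f)$. It satisfies $\|w\|_\vV\lesssim\|F\|_{M^2}+\|f\|_{B_2^{-1+s}}$.
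\item[(b)] If $L=1$ and $\Pi_0f=0$, the same holds for the equation $(\d_t-\lL)w=\div F+f$ with $\Pi_0w=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Uniqueness follows from the energy estimate. Suppose first that $\|F\|_{M^2}+\|f\|_{M^2}\le1$, and construct $w$ by starting from $0$ at times tending to $-\infty$. The energy estimate with weight $e^{-c|x-x_0|}$, for small $c=c(\lambda)$, gives $\sup_z\int_{Q_1(z)}w^2\lesssim1$.

We now use Campanato's argument. Fix $z=(t_0,x_0)$, and multiply $w$ by $e^{t-t_0}$ to remove the zero order term in $Q_1(z)$. For $R\le1$, let $w_1$ solve the resulting equation in $Q_R(z)$ with zero data on the parabolic boundary. The energy estimate and Poincar\'e's inequality give $\int_{Q_R}w_1^2\lesssim R^{4+2\nu}$. Applying \eqref{e:nash} to $w-w_1$, we see that $\Psi(\rho)=\inf_c\int_{Q_\rho(z)}|w-c|^2$ satisfies
\[
 \Psi(\rho)\lesssim(\rho/R)^{4+2\alpha}\Psi(R)+R^{4+2\nu}\;,\qquad \rho\le R\le1\;.
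\]
Since $\nu<\alpha$, iteration gives $\Psi(\rho)\lesssim\rho^{4+2\nu}$. By Campanato's criterion \cite[Chapter~IV]{Lieberman}, $\|w\|_{\cC_\fs^\nu}\lesssim1$. Then \eqref{e:caccioppoli} gives $\|\nabla w\|_{M^2}\lesssim1$.

For $f\in B_2^{-1+s}$, the function $w_0=(\d_t-\Delta+1)^{-1}f$ belongs to $B_2^{1+s}\subset\vV$, and $\gG f=w_0+\gG\div((a-\id)\nabla w_0)$. This proves (a).

For (b), the function $w_1=\gG(\div F+f)$ has zero spatial mean. By \eqref{e:decay}, $w_2(t)=\int_{-\infty}^tP_{r,t}w_1(r)\,{\rm d}r$ satisfies $\|w_2\|_{L^\infty}\lesssim\|w_1\|_{L^\infty}$. Since $w_2=\gG(w_1+w_2)$, part (a) bounds the solution $w=w_1+w_2$.
\end{proof}

\begin{lem}\label{lem:cauchy}
For $\psi\in\cC^\nu$ and $f\in M^1$, the problem $(\d_t-\lL)v=f$, $v(0)=\psi$ has a unique solution on $[0,1]$, and
\[
 \|v\|_\vV+\|Jv\|_\bullet\lesssim\|\psi\|_{\cC^\nu}+\|f\|_{\zZ_\bullet}\;.
\]
If $f=0$, then $\|v-\psi\|_{\cC_\fs^\nu}+|Jv|_\rs$ is bounded by a multiple of the H\"older seminorm $[\psi]_\nu$.
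\end{lem}

\begin{proof}
Uniqueness again follows from the energy estimate. By $\d_tv=\div q_v+\sD\bv$ and \eqref{e:embedding}, every pair satisfies
\[
 |\bv|_\bullet\lesssim\|(\nabla v,q_v)\|_{M^2}+\|\sD\bv\|_{\zZ_\bullet}\;.
\]
Let $\zeta$ be a cutoff equal to $1$ on $[0,1]$, and suppose first that $f=0$. The function $w_0=e^{|t|\Delta}\psi$ satisfies $|\nabla w_0|\lesssim|t|^{(\nu-1)/2}[\psi]_\nu$, so $\|\nabla w_0\|_{M^2}\lesssim[\psi]_\nu$. Set
\[
 F=\mathbf 1_{[0,1]}(t)\,(a-\id)\nabla w_0\;,\qquad w=e^t\,\gG\div(e^{-t}F)\;.
\]
Then $w=0$ for $t\le0$, and $v=w_0+w$ solves the problem on $[0,1]$. The pair
\[
 \bv=\big(w_0+\zeta w,\ \operatorname{sgn}(t)\nabla w_0+F+\zeta a\nabla w\big)
\]
extends $Jv$, and $\sD\bv=\zeta'w$. All claims for $f=0$ now follow from Lemma~\ref{lem:linear}(a).

For general $f$, take an extension and put $w=e^t\gG(\zeta e^{-t}f)$. Then $\sD(\zeta Jw)=\zeta^2f+\zeta'w$, so $\|\zeta w\|_\vV+\|\zeta Jw\|_\bullet\lesssim\|f\|_{\zZ_\bullet}$. It remains to add the solution with zero right hand side and initial value $\psi-w(0)$.
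\end{proof}

If $Jv_1,\dots,Jv_n$ are pairs and $\Phi\in C^2(\R^n)$, then
\begin{equation}\label{e:chain}
 (\d_t-\lL)\Phi(v)=\sum_k\d_k\Phi(v)\,(\d_t-\lL)v_k-\sum_{k,l}\d_k\d_l\Phi(v)\,\Gamma(Jv_k,Jv_l)\;.
\end{equation}
To see this, mollify $v_k$ and $q_k=a\nabla v_k$ in space-time and compute $\d_t\Phi(v)-\div\sum_k\d_k\Phi(v)q_k$. The mollifications of $v_k$, $(\nabla v_k,q_k)$ and $\sD Jv_k$ converge locally uniformly, in $L^2_{\rm loc}$ and in $L^1_{\rm loc}$ respectively, so one can pass to the limit.

\begin{lem}\label{lem:classical}
For $\xi\in L^\infty$, $C\in M^1$ and $\psi\in\cC^\nu$, equation \eqref{e:u} has a unique global solution. If two solutions satisfy $u_1\le u_2$ at time $s$, then they do so at all later times.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:cauchy}, the solution of $(\d_t-\lL)w=f$ with $w(s)=0$ satisfies $|w|\lesssim\tau^{\nu/2}\|f\|_{M^1}$ on $[s,s+\tau]$ for $\tau\le1$. The right hand side of \eqref{e:u} is bounded, and Lipschitz in $u$, with constant $k=c(|\xi|+|C|)\in M^1$. So the contraction principle in the supremum norm applies on intervals of a fixed length.

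For the comparison, let $w$ be as above with $f=k(u_1-u_2)_+$. Let $\Phi\in C^2(\R)$ be convex, zero on $(-\infty,0]$ and positive elsewhere. Integrate \eqref{e:chain} over a period. Applied to $\Phi(-w)$, this gives $w\ge0$. Applied to $\Phi(u_1-u_2-w)$, it then gives $u_1-u_2\le w$. Thus the supremum of $(u_1-u_2)_+$ on $[s,s+\tau]$ is at most $O(\tau^{\nu/2})$ times itself, and it vanishes for small $\tau$.
\end{proof}

\section{Oscillations and the two-scale expansion}

In this appendix, $a$ is $\eps$-close to the constant matrix $\bar a$.

\begin{lem}\label{lem:twoscale}
Let $\nu<s<1$, $\bar w\in B_2^{1+s}$ and $w=\gG(\d_t-\bar\lL+1)\bar w$. Then
\[
 \|w-\bar w\|_{\cC_\fs^\nu}+\|a\nabla w-\bar a\nabla\bar w\|_{B_\infty^{\nu-1}}\lesssim\eps^{s-\nu}\|\bar w\|_{B_2^{1+s}}\;.
\]
\end{lem}

\begin{proof}
Let $\|\bar w\|_{B_2^{1+s}}=1$. We have $w-\bar w=\gG\div((a-\bar a)\nabla\bar w)$ and $M^2\subset B_\infty^{\nu-1}$. So the left hand side is always $\lesssim\|\nabla\bar w\|_{M^2}$. This settles the case $\eps>1$. It also shows that the blocks of $\bar w$ with $2^j>1/\eps$ contribute $O(\eps^s)$ in total.

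By linearity, we may now replace $\bar w$ by one block $\Delta_j\bar w$ with $2^j\le1/\eps$. Put $n=4^j\|\Delta_j\bar w\|_{M^2}\le2^{j(1-s)}$. We prove the bound $\eps^{1-\nu}n$, whose sum over these $j$ is $O(\eps^{s-\nu})$.

The function $x_i+\phi_i$ solves the homogeneous equation and has oscillation $O(\eps)$ on cylinders of radius $\eps$. By \eqref{e:nash}, its oscillation on $Q_\rho$ is $O(\eps^{1-\nu}\rho^\nu)$ for $\rho\le\eps$. By \eqref{e:caccioppoli}, the average of $|b_i|$ on $Q_\rho$ is then $O((\eps/\rho)^{1-\nu})$. Together with \eqref{e:close} and \eqref{e:average}, this gives
\begin{equation}\label{e:corrector}
 \|\phi_i\|_{\cC_\fs^\nu}+\|b_i\|_{B_\infty^{\nu-1}}\lesssim\eps^{1-\nu}\;.
\end{equation}
Let $\Theta_i=\d_i\bar w$ and $w_1=\bar w+\phi_i\Theta_i$. A direct computation gives
\begin{gather*}
 a\nabla w_1-\bar a\nabla\bar w=b_i\Theta_i+\phi_i\,a\nabla\Theta_i\;,\\
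 (\d_t-\lL+1)(w-w_1)=\div(\phi_i\,a\nabla\Theta_i)-\phi_i\Theta_i-r\;,
\end{gather*}
where, since $\d_t\phi_i=\div b_i$,
\begin{equation}\label{e:r}
 r=\d_t(\phi_i\Theta_i)-\div(b_i\Theta_i)=\phi_i\,\d_t\Theta_i-b_i\cdot\nabla\Theta_i\;.
\end{equation}
By frequency localisation and \eqref{e:embedding},
\[
 2^j\|\Theta\|_{M^2}+\|\nabla\Theta\|_{M^2}+2^{-j}\|\d_t\Theta\|_{M^2}+\|\Theta\|_{\cC_\fs^\nu}\lesssim n\;.
\]
In particular, $\|\phi_i\,a\nabla\Theta_i\|_{M^2}+\|\phi_i\Theta_i\|_{\cC_\fs^\nu}\lesssim\eps^{1-\nu}n$. By Lemma~\ref{lem:linear}(a), it remains to show
\begin{equation}\label{e:r_bound}
 \|r\|_{B_2^{\nu-1}}+\|b_i\Theta_i\|_{B_\infty^{\nu-1}}\lesssim\eps^{1-\nu}n\;.
\end{equation}
Split $(\phi_i,b_i)$ into the sum of its blocks up to $j+3$ and its higher blocks. The identity \eqref{e:r} holds for each piece separately.

The low parts of $\phi_i$ and $b_i$ are $O(\eps)$ and $O(\eps2^j)$ in $L^\infty$. So they contribute $O(\eps n)$ to $b_i\Theta_i$ in $M^2$. They contribute to $\Delta_kr$ only for $2^k\lesssim2^j$. By the first form of \eqref{e:r}, this contribution is $\lesssim\eps2^kn\lesssim(\eps2^k)^{1-\nu}n$ in $M^2$.

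A block $k>j+3$ of $(\phi_i,b_i)$ produces frequencies of order $2^k$. By \eqref{e:corrector}, it contributes $O((\eps2^k)^{1-\nu}n)$ to $b_i\Theta_i$ in $L^\infty$. By the second form of \eqref{e:r}, it contributes the same amount to $r$ in $M^2$. This proves \eqref{e:r_bound}.
\end{proof}

\begin{lem}\label{lem:discrepancy}
Let $2\nu<\gamma<1$ and $(\d_t-\bar\lL)\bar w=f$ on $[0,1]$. Suppose $\|\bar w(0)\|_{\cC^\gamma}+\|f\|_{\zZ_\rs}\le1$, where $\zZ_\rs$ is defined with $\gamma$ in place of $\nu$. Then $\disc(\bar w)\lesssim\eps^{\gamma-2\nu}$.
\end{lem}

\begin{proof}
Extend $f$, and extend $\bar w$ to all times as $w_1+w_2$, where
\[
 w_1=\zeta e^t(\d_t-\bar\lL+1)^{-1}(\zeta e^{-t}f)\;,\qquad w_2=e^{|t|\bar\lL}\big(\bar w(0)-w_1(0)\big)\;,
\]
and $\zeta$ is a cutoff equal to $1$ on $[0,1]$. By \eqref{e:embedding} with exponent $\gamma$, $w_1$ is bounded in $B_2^{1+\gamma-2\kappa}$ and in $\cC_\fs^\gamma$. The Morrey norms decrease when $\gamma$ is replaced by $\nu$, and we use the exponent $\nu$ from now on.

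We have $|(\d_t-\bar\lL+1)w_2|\lesssim1+|t|^{\gamma/2-1}$. The $j$-th block of this function is $O(1+(4^{-j}+|t|)^{\gamma/2-1})$, which is $O(2^{j(1-\gamma+\nu)})$ in $M^2$. Hence $\bar w$ is bounded in $B_2^{1+\gamma-\nu}$.

Let $w$ be as in Lemma~\ref{lem:twoscale}, with $s=\gamma-\nu$. Since $\sD(Jw-\bar J\bar w)=\bar w-w$, that lemma gives $\|Jw-\bar J\bar w\|_\rw\lesssim\eps^{\gamma-2\nu}$. On $[0,1]$, the function $w$ solves $(\d_t-\lL)w=f+\bar w-w$. Its right hand side and initial value differ from $f$ and $\bar w(0)$ by $O(\eps^{\gamma-2\nu})$ in $L^\infty$ and $\cC^\nu$. Lemma~\ref{lem:cauchy} completes the proof.
\end{proof}

\section{Para-products in Besov--Morrey spaces}\label{sec:para}

We take the usual dyadic partition of unity \cite[Chapter~2]{BCD} as a function of the parabolic norm $(\tau^2+|k|^4)^{1/4}$ of the space-time frequency $(\tau,k)$. This defines $\Delta_j$ for $j\ge-1$. We write $f\prec h=\sum_{i\le j-2}\Delta_if\,\Delta_jh$.

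The norms of $M^\infty\subset M^2\subset M^1$ are translation invariant and satisfy H\"older's inequality. In particular, convolution with an integrable kernel is bounded on them. The standard proofs of the following facts use nothing else. The operators $\nabla$ and $\d_t$ lower the index $s$ of $B_r^s$ by $1$ and $2$. For constant $\bar a$, the operator $(\d_t-\bar\lL+1)^{-1}$ raises it by $2$. We have $B_r^s\subset M^r\subset B_r^0$ for $s>0$. For $0<s<1$,
\begin{equation}\label{e:increments}
 \|f\|_{B_r^s}\asymp\|f\|_{M^r}+\sup_{z\ne0}|z|_\fs^{-s}\|f(\cdot+z)-f\|_{M^r}\;,
\end{equation}
so that $B_\infty^s=\cC_\fs^s$. Writing $\Delta_jv=(\d_t-\Delta)^{-1}\Delta_j(\d_tv-\div\nabla v)$, we also have
\begin{equation}\label{e:high}
 \|\Delta_jv\|_{M^r}\lesssim2^{-j}\|\Delta_j\nabla v\|_{M^r}+4^{-j}\|\Delta_j\d_tv\|_{M^r}\;,\qquad j\ge0\;.
\end{equation}

The rapid decay of the kernel of $\Delta_j$ gives
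\begin{equation}\label{e:average}
 \|\Delta_jf\|_{L^\infty}\lesssim\sup_z2^{4j}\int_{Q_{2^{-j}}(z)}|f|\;.
\end{equation}
Using a slightly wider block, we may put $\Delta_jf$ in place of $f$ on the right. Hence $\|\Delta_jf\|_{L^\infty}\lesssim2^{2j(1-\nu)/r}\|\Delta_jf\|_{M^r}$. Since $\|f\|_{M^2}^2\le\|f\|_{M^1}\|f\|_{L^\infty}$, we obtain
\begin{equation}\label{e:embedding}
 B_1^s\subset B_2^{s-1+\nu}\subset B_\infty^{s-2+2\nu}\;.
\end{equation}

Let $f^\ell(t,x)=f(t_0+\ell^2t,\ell x)$ with $\ell=2^{-n}\le1$. Then $\|f^\ell\|_{M^r}\le\ell^{-2(1-\nu)/r}\|f\|_{M^r}$. Moreover $\Delta_jf^\ell=(\Delta_{j+n}f)^\ell$ for $j\ge0$, and $\Delta_{-1}f^\ell=\sum_{j<n}(\Delta_jf)^\ell$. Therefore
\begin{equation}\label{e:scaling}
 \|f^\ell\|_{B_r^{-s}}\lesssim\ell^{-s-2(1-\nu)/r}\|f\|_{B_r^{-s}}\;,\qquad s>0\;.
\end{equation}
The reverse inequality holds with a constant depending on $\ell$.

\begin{lem}\label{lem:bony}
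Let $r,r_1,r_2\in\{1,2,\infty\}$ with $1/r=1/r_1+1/r_2$. Then $\prec$ is bounded from $M^{r_1}\times B_{r_2}^{s_2}$ to $B_r^{s_2}$. From $B_{r_1}^{s_1}\times B_{r_2}^{s_2}$ to $B_r^{s_1+s_2}$, the operation $\prec$ is bounded if $s_1<0$, and $\circ$ is bounded if $s_1+s_2>0$. Consequently, smooth cutoffs in time act boundedly on each $B_r^s$, and for $0<s<\nu$,
\begin{equation}\label{e:products}
 \|kf\|_{B_r^{-s}}\lesssim\|k\|_{\cC_\fs^\nu}\|f\|_{B_r^{-s}}\;,\qquad \|kf\|_{\zZ_\rw}\lesssim\|k\|_{B_2^{1-\kappa}}\|f\|_{\zZ_\rw}\;.
\end{equation}
\end{lem}

\begin{proof}
The $j$-th term of $f\prec h$ has its spectrum in an annulus of size $2^j$, and that of $f\circ h$ in a ball of size $2^j$. The first claims follow from H\"older's inequality by summing geometric series, as in \cite[Section~2.8]{BCD}.

In both estimates of \eqref{e:products}, $k$ is bounded and $f$ has negative regularity. This controls $k\prec f$, $f\prec k$ and the three remaining terms that involve $\Delta_{-1}$. The term $k\circ f$ belongs to $B_r^{\nu-s}$ in the first case, and to $B_1^\kappa\subset\zZ_\rw$ in the second.
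\end{proof}

\begin{thebibliography}{99}

\bibitem{Allaire} G. Allaire. Homogenization and two-scale convergence. \emph{SIAM J. Math. Anal.} 23 (1992).

\bibitem{AKM} S. Armstrong, T. Kuusi and J.-C. Mourrat. \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}. Springer, 2019.

\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin. \emph{Fourier Analysis and Nonlinear Partial Differential Equations}. Springer, 2011.

\bibitem{CFW} A. Chandra, G. de Lima Feltes and H. Weber. A priori bounds for 2-d generalised parabolic Anderson model. arXiv:2402.05544.

\bibitem{CFX} Y. Chen, B. Fehrman and W. Xu. Periodic homogenisation for two dimensional generalised parabolic Anderson model. arXiv:2401.05718.

\bibitem{CX1} Y. Chen and W. Xu. Periodic homogenisation for $P(\phi)_2$. arXiv:2311.16398.

\bibitem{CX2} Y. Chen and W. Xu. Operator dependent para-controlled calculus, periodic homogenisation and singular PDEs. arXiv:2404.16320.

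\bibitem{CR} L. Chiarini and W. Ruszel. Stochastic homogenization of Gaussian fields on random media. \emph{Ann. Henri Poincar\'e} 25 (2024).

\bibitem{CS} N. Clozeau and H. Singh. Renormalisation of singular SPDEs with correlated coefficients. arXiv:2507.23737.

\bibitem{Doss} H. Doss. Liens entre \'equations diff\'erentielles stochastiques et ordinaires. \emph{Ann. Inst. H. Poincar\'e Sect. B} 13 (1977).

\bibitem{ES} S. Esquivel and F. Schwarzfischer. A priori bounds for the generalized parabolic Anderson model in the full subcritical regime. arXiv:2608.22911.

\bibitem{GS} J. Geng and Z. Shen. Uniform regularity estimates in parabolic homogenization. \emph{Indiana Univ. Math. J.} 64 (2015).

\bibitem{GIP} M. Gubinelli, P. Imkeller and N. Perkowski. Paracontrolled distributions and singular PDEs. \emph{Forum Math. Pi} 3 (2015).

\bibitem{Hairer} M. Hairer. A theory of regularity structures. \emph{Invent. Math.} 198 (2014).

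\bibitem{HL} M. Hairer and C. Labb\'e. A simple construction of the continuum parabolic Anderson model on $\R^2$. \emph{Electron. Commun. Probab.} 20 (2015).

\bibitem{HS1} M. Hairer and H. Singh. Periodic space-time homogenisation of the $\phi^4_2$ equation. \emph{J. Funct. Anal.} 288 (2025).

\bibitem{HS2} M. Hairer and H. Singh. Homogenisation of singular SPDEs. arXiv:2510.19339.

\bibitem{JKO} V. V. Jikov, S. M. Kozlov and O. A. Oleinik. \emph{Homogenization of Differential Operators and Integral Functionals}. Springer, 1994.

\bibitem{KY} H. Kozono and M. Yamazaki. Semilinear heat equations and the Navier--Stokes equation with distributions in new function spaces as initial data. \emph{Comm. Partial Differential Equations} 19 (1994).

\bibitem{Lieberman} G. M. Lieberman. \emph{Second Order Parabolic Differential Equations}. World Scientific, 1996.

\bibitem{LZ} T. J. Lyons and W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158 (1988).

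\bibitem{Moser} J. Moser. A Harnack inequality for parabolic differential equations. \emph{Comm. Pure Appl. Math.} 17 (1964).

\bibitem{MT} F. Murat and L. Tartar. $H$-convergence. In \emph{Topics in the Mathematical Modelling of Composite Materials}. Birkh\"auser, 1997.

\bibitem{Nash} J. Nash. Continuity of solutions of parabolic and elliptic equations. \emph{Amer. J. Math.} 80 (1958).

\bibitem{SZZ} H. Shen, R. Zhu and X. Zhu. Global well-posedness for 2D generalized parabolic Anderson model via paracontrolled calculus. arXiv:2402.19137.

\bibitem{Sussmann} H. J. Sussmann. On the gap between deterministic and stochastic ordinary differential equations. \emph{Ann. Probab.} 6 (1978).

\bibitem{ZKO} V. V. Zhikov, S. M. Kozlov and O. A. Oleinik. $G$-convergence of parabolic operators. \emph{Russian Math. Surveys} 36 (1981).

\end{thebibliography}

\end{document}
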